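\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,esint,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assump}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Everywhere regularity via a reverse H\"older inequality in time]
{Everywhere regularity for degenerate parabolic systems and power-law fluids in the plane via a reverse H\"older inequality in time}
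\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider monotone parabolic systems with general $\varphi$-growth and time-independent lateral data. In two space dimensions we prove that the gradient of the solution is H\"older continuous at every interior point. The system may be degenerate or singular, and no Uhlenbeck structure is assumed, not even near the origin. The same method gives global regularity for two-dimensional periodic flows of power-law fluids, for every exponent $p>1$. In higher dimensions, under the assumptions of the known partial regularity theory, every time slice of the singular set has Hausdorff dimension less than $n-2$. These results rest on a new estimate: the time derivative is H\"older continuous in time with values in $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singular set of solutions to the autonomous system
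\begin{equation}\label{system}
\partial_t u-\div A(Du)=0\quad\text{in }\Omega_T=\Omega\times(0,T),\qquad \Omega\subset\R^n,
\end{equation}
where $A$ is monotone and its growth is described by an Orlicz function $\varphi$, see Assumption~\ref{A1}. For smooth nondegenerate stationary systems the picture is classical. Singularities occur when $n\ge3$ \cite{SY}, they form a set of dimension less than $n-2$, and they do not occur when $n=2$; see \cite{Min}.

For degenerate evolution problems, everywhere regularity is known under the Uhlenbeck structure \cite{DF,OSSU}. For general systems of $p$-growth, B\"ogelein, Duzaar and Mingione \cite{BDM} proved that $Du$ is H\"older continuous outside a null set, provided that $A$ approaches the $p$-Laplacian at the origin. Ok, Scilla and Stroffolini \cite{OSS} extended this theorem to general growth, and B\"auerlein \cite{Bau} to H\"older continuous coefficients. Bounds on the dimension of the singular set in the nondegenerate case can be found in \cite{DMS}. The theorems of \cite{BDM,OSS} leave open how large the singular set can be, and whether it is empty in the plane.

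Let us recall what is known in the plane. Ne\v cas and \v Sver\'ak \cite{NS} proved everywhere regularity for uniformly parabolic systems. They showed that $\partial_tu\in L^\infty_tL^{2+\delta}_x$ and then treated each time slice as an elliptic problem. Frehse and Seregin \cite{FSe} dealt with systems whose ellipticity behaves like $(1+|Du|)^{p-2}$; see also \cite{BK}. The question is of particular interest for the generalized Navier--Stokes system
\begin{equation}\label{fluid}
\partial_tu+u\cdot\nabla u-\div A(\cE u)+\nabla\pi=b,\qquad\div u=0,
\end{equation}
where $\cE u$ is the symmetric gradient and the model stress is
\begin{equation}\label{model}
A(P)=(\mu+|P|)^{p-2}P,\qquad \mu\ge0,\quad 1<p<\infty.
\end{equation}
For $\mu>0$, H\"older continuity of the velocity gradient was proved by Kaplick\'y, M\'alek and Star\'a \cite{KMS} for periodic flows with $\frac43<p\le2$, and by Kaplick\'y \cite{Kap} for the Dirichlet problem with $2\le p<4$. The power law $\mu=0$ was treated by Diening, Kaplick\'y and Schwarzacher \cite{DKS} in the stationary case. To our knowledge, the evolution problem with $\mu=0$ has remained open for every $p\ne2$.

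The obstacle is that $\partial_tu$ solves a linear system whose coefficients are comparable to $\varphi''(|Du|)$. In the degenerate and singular cases they have no two-sided bounds, even if $Du$ is bounded, so the linear higher integrability theory does not apply. Energy estimates give $\partial_tu\in L^\infty_tL^2_x$. Frehse and Schwarzacher \cite{FSc} added half a derivative in time, in the Nikolskii sense. Both bounds are exactly critical in the plane.

We now state our results. In Theorems~\ref{thm:plane}, \ref{thm:slice} and \ref{thm:time}, $u$ is the weak solution of \eqref{system} in an arbitrary bounded open set, with initial datum in $L^2$ and time-independent lateral datum in $W^{1,\varphi}$, see Section~\ref{sec:weak}. The number $p>\frac{2n}{n+2}$ is the lower index of $\varphi$ in \eqref{pq}. In the plane this only means $p>1$.

\begin{theorem}\label{thm:plane}
Let $A$ satisfy Assumption~\ref{A1}.
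\begin{enumerate}
\item[(i)] If $n=2$, then $Du\in C^{\alpha,\alpha/2}_{\loc}(\Omega_T)$ for some $\alpha\in(0,1)$.
\item[(ii)] If $3\le n\le\min\{p+2,2p\}$, then $u$ is locally H\"older continuous in $\Omega_T$.
\end{enumerate}
\end{theorem}

Here $A$ need not be differentiable or have a potential. In the next theorem, $\Sigma$ is the set of points of $\Omega_T$ having no neighborhood in which $Du$ is H\"older continuous. Under its assumptions, $|\Sigma|=0$ by \cite{OSS}.

\begin{theorem}\label{thm:slice}
Let $n\ge3$ and let $A$ satisfy Assumptions~\ref{A1} and \ref{A2}. There is $\delta_0>0$ such that
\[
\dim_{\mathcal H}\{x\in\Omega:(x,t)\in\Sigma\}\le n-2-\delta_0\qquad\text{for every }t\in(0,T).
\]
\end{theorem}

\begin{theorem}\label{thm:fluid}
Let $A$ satisfy Assumption~\ref{A1} on symmetric $2\times2$ matrices, with $\varphi''$ almost monotone. This includes \eqref{model} for all $p>1$ and $\mu\ge0$. Let $T>0$, $b\in C^1(\T^2\times[0,T],\R^2)$, and let $u_0\in W^{1,2}(\T^2,\R^2)$ be divergence free. Then \eqref{fluid} has exactly one weak solution $u\in L^\infty(0,T;W^{1,2})$ with $u(0)=u_0$, and
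\[
Du\in C^{\alpha,\alpha/2}_{\loc}(\T^2\times(0,T))\qquad\text{for some }\alpha\in(0,1).
\]
\end{theorem}

The common source of these results is a gain of regularity in time, which holds in every dimension. The function $V$ is defined in \eqref{V}.

\begin{theorem}\label{thm:time}
Let $A$ satisfy Assumption~\ref{A1}. There are $\gamma,\delta>0$ such that, for every compact interval $J\subset(0,T)$,
\[
\partial_tu\in C^\gamma(J;L^2(\Omega))\cap L^\infty(J;L^{2+\delta}(\Omega)).
\]
Moreover $V(Du)\in W^{1,2}(J;L^2(\Omega))$, and there is $C$ such that
\begin{equation}\label{morrey}
\int_I\int_\Omega|\partial_tV(Du)|^2\dd x\dd t\le C|I|^{2\gamma}\qquad\text{for all intervals }I\subset J.
\end{equation}
\end{theorem}

All the exponents depend only on $n,N$ and the constants in the assumptions.

We follow \cite{NS} in passing from $\partial_tu\in L^{2+\delta}$ to an elliptic problem on each slice. The new ingredient is the inequality
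\[
\fint_{\frac12I}\cD\dd t\le c\Big(\fint_I\cD^{1/2}\dd t\Big)^2,\qquad \cD(t)=\int_\Omega|\partial_tV(Du)|^2\dd x,
\]
in the time variable alone. Its proof uses only linear combinations of values of $u$ and $\partial_t u$ as test functions, so it is not affected by the pressure. The degeneracy is handled by an elementary lemma on curves in matrix space. Comparing $\partial_tu$ with its time averages is an idea of \cite{FSc}. For linear uniformly parabolic systems, H\"older continuity in time with values in a Lebesgue space was obtained by other methods in \cite{ABES}.

Two comments on the hypotheses are in order. First, we assume monotonicity explicitly. It is also used in \cite{OSS}, and it cannot be replaced by the Legendre--Hadamard condition, which allows nowhere $C^1$ solutions even in the plane \cite{MRS,GKY}. Second, our argument is global in space. It does not cover purely local solutions, whose lateral values may be rough in time, and we do not discuss regularity up to $\partial\Omega$.

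\textit{Overview of the paper.} Section~\ref{sec:prelim} contains the notation and the assumptions. In Section~\ref{sec:time} we prove the reverse H\"older inequality and Theorem~\ref{thm:time}. Section~\ref{sec:cacc} is devoted to estimates for stationary systems. We use them in Section~\ref{sec:iter} to prove Theorems~\ref{thm:plane} and \ref{thm:slice}. Fluids are treated in Section~\ref{sec:fluid}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\|\cdot\|_r$ for the $L^r$ norm in the space variable, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2$. We set $Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$, and $(f)_G$ is the mean of $f$ over $G$. For an interval $I$, $\theta I$ is the concentric interval of length $\theta|I|$. The constants $c$, and those in the relation $\sim$, depend only on the dimensions and the constants in the assumptions. The constants $C$ may also depend on the data and on the compact sets under consideration. They never depend on the index of a Galerkin approximation.

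\subsection{Orlicz functions and related operators}
Throughout, $\varphi\in C^1([0,\infty))\cap C^2((0,\infty))$ is an $N$-function with $\varphi(1)=1$ and
\begin{equation}\label{pq}
\frac{2n}{n+2}<p\le\frac{t\varphi''(t)}{\varphi'(t)}+1\le q\qquad\text{for }t>0,
\end{equation}
where $n\ge2$ and, without loss of generality, $q\ge2$. Thus $t^{1-p}\varphi'(t)$ is nondecreasing and $t^{1-q}\varphi'(t)$ is nonincreasing. We call $\varphi''$ almost monotone if it is comparable to a monotone function. Let $\X$ denote either $\R^{Nn}$ or the space of symmetric $2\times2$ matrices. Set
\begin{equation}\label{V}
a(t):=\frac{\varphi'(t)}t,\qquad V(P):=\sqrt{a(|P|)}\,P\quad(P\in\X),\qquad V(0):=0.
\end{equation}
Then $V$ is a homeomorphism of $\X$ and $|V(P)|^2\sim\varphi(|P|)$. By \cite[Lemma 3]{DE},
\begin{equation}\label{Vequiv}
|V(P)-V(Q)|^2\sim a(|P|+|Q|)|P-Q|^2.
\end{equation}
In particular $|DV(P)Z|^2\sim a(|P|)|Z|^2$ for $P\neq0$, the inverse of $V$ is locally H\"older continuous, and
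\begin{equation}\label{Vfacts}
|P|^p\le c(1+|V(P)|^2),\qquad
\varphi(|P-Q|)\le c\big(|V(P)|+|V(Q)|\big)|V(P)-V(Q)|.
\end{equation}

\subsection{Assumptions and weak solutions}\label{sec:weak}

\begin{assump}\label{A1}
The map $A:\X\to\X$ is continuous, $A(0)=0$, and there are $0<\nu\le L$ such that, for $P\ne Q$,
\begin{align*}
(A(P)-A(Q)):(P-Q)&\ge\nu\,a(|P|+|Q|)|P-Q|^2,\\
|A(P)-A(Q)|&\le L\,a(|P|+|Q|)|P-Q|.
\end{align*}
\end{assump}

It follows that $|A(P)|\le L\varphi'(|P|)$ and that, for some $c_0>0$,
\begin{equation}\label{mono}
(A(P)-A(Q)):(P-Q)\ge c_0|V(P)-V(Q)|^2.
\end{equation}
The remaining hypotheses of \cite{OSS} are needed only in Theorem~\ref{thm:slice}.

\begin{assump}\label{A2}
$A$ is $C^1$ away from the origin. For some $\gamma_0\in(0,1)$,
\[
|DA(P)-DA(Q)|+|D^2(\varphi(|P|))-D^2(\varphi(|Q|))|\le L\Big(\frac{|P-Q|}{|P|}\Big)^{\gamma_0}\varphi''(|P|)
\]
whenever $P\neq0$ and $|P-Q|\le\frac12|P|$. Moreover, $|A(P)-a(|P|)P|/\varphi'(|P|)\to0$ as $P\to0$.
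\end{assump}

Let $\Omega$ be bounded and open, $u_0\in L^2(\Omega,\R^N)$ and $g\in (W^{1,\varphi}\cap L^2)(\Omega,\R^N)$. A \emph{weak solution} of \eqref{system} with these data is a distributional solution $u\in C([0,T];L^2)$ such that
\[
Du\in L^\varphi(\Omega_T),\qquad u(t)-g\in W^{1,\varphi}_0(\Omega)\ \text{ for a.e. }t,\qquad u(0)=u_0.
\]
It exists and is unique by the monotonicity method \cite[Ch.~2]{Lions}, which applies since $L^\varphi$ is reflexive. Note that $W^{1,\varphi}_0\subset L^2$ by \eqref{pq}.

A weak solution of \eqref{fluid} is a divergence-free field $u\in C([0,T];L^2(\T^2))$ with $\cE u\in L^\varphi(\T^2\times(0,T))$ that satisfies the system when tested with smooth divergence-free fields.

\section{Reverse H\"older inequality in time}\label{sec:time}

\subsection{A lemma on curves}
The following lemma is where the degeneracy is dealt with.

\begin{lemma}\label{lem:curve}
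Let $I$ be a compact interval and $\xi\in C^1(I,\X)$. Suppose that $V(\xi)$ is absolutely continuous, and set $\ell:=\int_I|V(\xi)'|\dd t$ and $\bar A:=\fint_IA(\xi)\dd t$. Then
\[
\Big(\osc_IA(\xi)\Big)\Big(\osc_I\xi\Big)+\Big|\int_I(A(\xi)-\bar A):\xi'\dd t\Big|\le c\,\ell^2 .
\]
\end{lemma}

\begin{proof}
Let $\lambda:=\max_I|\xi|$, which we may assume positive. If $\min_I|\xi|\ge\lambda/2$, then $|V(\xi)'|\sim\sqrt{a(\lambda)}|\xi'|$ and $\osc A(\xi)\le c\,a(\lambda)\osc\xi$. Both terms are then bounded by $c\,a(\lambda)(\int_I|\xi'|\dd t)^2\le c\ell^2$.

If $\min_I|\xi|<\lambda/2$, then $|V(\xi)|^2=|\xi|\varphi'(|\xi|)$ takes both the value $\lambda\varphi'(\lambda)$ and a value at most half as large. Hence $\lambda\varphi'(\lambda)\le c\ell^2$. This bounds the product of the oscillations and the term $|\bar A:\int_I\xi'\dd t|$. Finally, almost everywhere,
\begin{equation}\label{AV}
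|A(\xi)||\xi'|\le c|V(\xi)||V(\xi)'|,
\end{equation}
the left hand side being zero where $\xi=0$. Thus $\int_I|A(\xi)||\xi'|\dd t\le c\sqrt{\lambda\varphi'(\lambda)}\,\ell\le c\ell^2$.
\end{proof}

\subsection{Estimates for Galerkin systems}
In this subsection $\Omega$ is a bounded open set or a torus, $H$ is a finite-dimensional subspace of $L^2(\Omega,\R^N)$, and $\cB:H\to L^\infty(\Omega,\X)$ is linear. Let $\xi_0\in L^\varphi(\Omega,\X)$ and $f\in C^1([0,T];L^2)$. We suppose that $u\in C^1([0,T];H)$ satisfies
\begin{equation}\label{gal}
\langle v,\phi\rangle+\langle A(\xi),\cB\phi\rangle=\langle f,\phi\rangle\quad\text{for all }\phi\in H,
\qquad v:=\partial_tu,\quad\xi:=\xi_0+\cB u.
\end{equation}
We abbreviate $V=V(\xi)$. No constant below depends on $H$ or $\cB$.

\begin{lemma}\label{lem:energy}
We have $V\in W^{1,2}(0,T;L^2)$. With $\cD:=\|\partial_tV\|^2$, for all $0\le t_1<t_2<T$ and all nonnegative $\zeta\in C^1([0,T])$,
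\begin{equation}\label{energy}
\Big[\tfrac12\zeta\|v\|^2\Big]_{t_1}^{t_2}+c_0\int_{t_1}^{t_2}\zeta\cD\dd t\le\int_{t_1}^{t_2}\Big(\tfrac12\zeta'\|v\|^2+\zeta\langle f',v\rangle\Big)\dd t.
\end{equation}
\end{lemma}

\begin{proof}
Denote by a superscript $\tau$ the forward difference quotient in time. Subtract the equations at the times $t+\tau$ and $t$, and test with $u^\tau$. By \eqref{mono},
\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|u^\tau\|^2+c_0\|V^\tau\|^2\le\langle f^\tau,u^\tau\rangle .
\]
As $\tau\to0$, we have $u^\tau\to v$ and $f^\tau\to f'$ uniformly in time. So $V^\tau$ is bounded in $L^2_tL^2_x$, which gives the first claim. Multiplying by $\zeta$, integrating and letting $\tau\to0$ gives \eqref{energy}.
\end{proof}

In particular, for a.e. $x$ the curve $\xi(x,\cdot)$ satisfies the assumptions of Lemma~\ref{lem:curve}.

\begin{lemma}\label{lem:first}
Suppose that $|\langle f',v\rangle|\le\frac{c_0}2\cD+k(t)(1+\|v\|^2)$ a.e., where $k\ge0$ and
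\[
\int_0^T\big(\|V\|^2+\|f\|^2+k\big)\dd t\le K.
\]
Then $\sup_{t<T}t^2\|v(t)\|^2+\int_0^Tt^2\cD\dd t\le C$, with $C$ depending only on $K,T$ and the constants in the assumptions.
\end{lemma}

\begin{proof}
Testing \eqref{gal} with $v$ and using \eqref{AV}, we get $\|v\|^2\le c\|V\|\cD^{1/2}+\|f\|^2$. Therefore
\[
t\|v\|^2\le\tfrac{c_0}4t^2\cD+c\|V\|^2+t\|f\|^2 .
\]
Insert this in \eqref{energy} with $\zeta=t^2$ and $t_1=0$. We obtain
\[
\tfrac12t_2^2\|v(t_2)\|^2+\tfrac{c_0}4\int_0^{t_2}t^2\cD\dd t\le C+\int_0^{t_2}k\,t^2\|v\|^2\dd t,
\]
and Gronwall's lemma concludes the proof.
\end{proof}

We come to the main estimate.

\begin{proposition}\label{prop:main}
Let $J\subset(0,T)$ be an interval and $\sigma\in(0,1)$. Suppose that $\sup_J\|v\|+\int_J\cD\dd t\le K$, and that for every interval $I\subset J$
\begin{equation}\label{fhyp}
\sup_{t,t'\in I}\|f(t)-f(t')\|+\int_I|\langle f',v\rangle|\dd t\le K|I|^\sigma .
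\end{equation}
There is $\gamma=\gamma(p,q,\nu,L,\sigma)>0$ such that, for every $J'\Subset J$,
\[
\|v\|_{C^\gamma(J';L^2)}\le C\qquad\text{and}\qquad\int_I\cD\dd t\le C|I|^{2\gamma}\quad\text{for all intervals }I\subset J'.
\]
The constant $C$ depends only on $K,\sigma,J,J'$ and the constants in the assumptions.
\end{proposition}

\begin{proof}
For $I=[t_1,t_2]\subset J$, set
\[
\fm(I):=\int_I\cD\dd t,\qquad\Lambda(I):=\int_I\cD^{1/2}\dd t,\qquad w:=\fint_Iv\dd t=\frac{u(t_2)-u(t_1)}{|I|}\in H.
\]

\textit{Step 1. (Poincar\'e type inequalities)}
Let $\bar A$ and $\bar f$ be the time averages of $A(\xi)$ and $f$ over $I$. Subtracting from \eqref{gal} its average, we have for $t\in I$ and $\phi\in H$
\begin{equation}\label{sub}
\langle v(t)-w,\phi\rangle=-\langle A(\xi(t))-\bar A,\cB\phi\rangle+\langle f(t)-\bar f,\phi\rangle .
\end{equation}
Let $\ell(x):=\int_I|\partial_tV(x,t)|\dd t$. By Minkowski's inequality, $\|\ell\|\le\Lambda(I)$.

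First take $\phi=v(t)$, so that $\cB\phi=\partial_t\xi$, and integrate over $I$. Since $\int_I\langle v-w,w\rangle\dd t=0$, Lemma~\ref{lem:curve}, applied at a.e. $x$, gives
\begin{equation}\label{poin}
\fint_I\|v-w\|^2\dd t\le c\frac{\Lambda(I)^2}{|I|}+C|I|^\sigma .
\end{equation}
Next take $\phi=w$. Since $|\cB w|\le|I|^{-1}\osc_I\xi$, the same lemma gives
\[
|\langle v(t)-w,w\rangle|\le c\frac{\Lambda(I)^2}{|I|}+C|I|^\sigma\qquad\text{for }t\in I.
\]
As $\|v\|^2-\|w\|^2=\|v-w\|^2+2\langle v-w,w\rangle$, we conclude that
\begin{equation}\label{poin2}
\fint_I\big|\|v\|^2-\|w\|^2\big|\dd t\le c\frac{\Lambda(I)^2}{|I|}+C|I|^\sigma .
\end{equation}

\textit{Step 2. (Reverse H\"older inequality)}
Apply \eqref{energy} with a cut-off function $\zeta$ supported in $I$, such that $0\le\zeta\le1$, $\zeta=1$ on $\frac12I$ and $|\zeta'|\le c/|I|$. Since $\int\zeta'\dd t=0$, we may replace $\|v\|^2$ by $\|v\|^2-\|w\|^2$ on the right hand side. By \eqref{poin2} and \eqref{fhyp}, there is $c_1=c_1(p,q,\nu,L)\ge1$ such that
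\begin{equation}\label{RH}
\fm(\tfrac12I)\le c_1\frac{\Lambda(I)^2}{|I|}+C|I|^\sigma .
\end{equation}

\textit{Step 3. (Decay estimate)}
We use Widman's hole-filling trick \cite{Wid}. Let $\theta:=1/(4c_1)$. The Cauchy--Schwarz inequality, applied separately on $\theta I$ and on $I\setminus\theta I$, gives
\[
\frac{\Lambda(I)^2}{|I|}\le2\theta\,\fm(I)+2\big(\fm(I)-\fm(\theta I)\big).
\]
Since $\fm(\theta I)\le\fm(\frac12I)$, it follows from \eqref{RH} that
\[
\fm(\theta I)\le\vartheta\,\fm(I)+C|I|^\sigma,\qquad\vartheta:=\frac{2c_1+\frac12}{2c_1+1}<1.
\]
Choose $\gamma>0$ with $2\gamma<\sigma$ and $\theta^{2\gamma}>\vartheta$. Iterating on intervals centered in $J'$, we obtain $\fm(I)\le C|I|^{2\gamma}$ for $I\subset J'$. Since $\Lambda(I)^2\le|I|\fm(I)$, \eqref{poin} now gives $\fint_I\|v-w\|^2\dd t\le C|I|^{2\gamma}$. Campanato's criterion, which holds for functions with values in a Hilbert space, completes the proof.
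\end{proof}

\subsection{Higher integrability of the time derivative}
Regularity in time yields integrability in space.

\begin{lemma}\label{lem:interp}
Let $J$ be a compact interval, $|\Omega|<\infty$ and $r>2$. If $u\in C^{1,\gamma}(J;L^2(\Omega))$ and $\sup_J\|u\|_r<\infty$, then $\sup_J\|\partial_tu\|_{2+\delta}<\infty$ for some $\delta=\delta(\gamma,r)>0$.
\end{lemma}

\begin{proof}
Fix $t\in J$ and $0<\tau\le|J|/2$, and let $w$ be a forward or backward difference quotient of $u$ at $t$ with step $\tau$. Then $\|\partial_tu(t)-w\|\le C\tau^\gamma$ and $\|w\|_r\le C/\tau$. Hence
\[
|\{|\partial_tu(t)|>2\lambda\}|\le C\tau^{2\gamma}\lambda^{-2}+C(\tau\lambda)^{-r}.
\]
For $\lambda\ge1$ choose $\tau=\frac12|J|\lambda^{-(r-2)/(2r)}$. Both terms then decay like a power of $\lambda$ with exponent less than $-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Let $H_k\subset C_c^\infty(\Omega,\R^N)$ be increasing finite-dimensional spaces whose union is dense in $W_0^{1,\varphi}$. Let $\tilde u_k$ solve \eqref{gal} with $H=H_k$, $\cB=D$, $\xi_0=Dg$, $f=0$, and with $\tilde u_k(0)$ the $L^2$ projection of $u_0-g$. Set $u_k:=g+\tilde u_k$. Testing with $\tilde u_k$ and using Young's inequality, we get
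\[
\sup_t\|u_k\|^2+\int_0^T\|V(Du_k)\|^2\dd t\le C.
\]
Together with Peano's theorem, this gives existence on $[0,T]$. Minty's argument \cite[Ch.~2]{Lions} shows that $u_k$ converges weakly to $u$ and that
\[
\int_{\Omega_T}(A(Du_k)-A(Du)):(Du_k-Du)\dd x\dd t\to0.
\]
By \eqref{mono}, $V(Du_k)\to V(Du)$ in $L^2(\Omega_T)$.

Lemma~\ref{lem:first} and Proposition~\ref{prop:main} apply uniformly in $k$, and their bounds pass to the limit. This proves $\partial_tu\in C^\gamma(J;L^2)$ and \eqref{morrey}. In particular,
\begin{equation}\label{Vtime}
V(Du)\in C^{1/2}(J;L^2(\Omega)).
\end{equation}
So $u-g$ is bounded in $W_0^{1,p}(\Omega)$ for $t\in J$, and this space embeds in $L^r$ for some $r>2$. Lemma~\ref{lem:interp}, applied to $u-g$, concludes the proof.
\end{proof}

By \eqref{Vtime}, the map $t\mapsto A(Du(t))$ is continuous in $L^1$. Therefore, for \emph{every} $t\in J$,
\begin{equation}\label{slice}
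\div A(Du(t))=\partial_tu(t)\ \text{ in }\Omega,\qquad\|V(Du(t))\|+\|\partial_tu(t)\|_{2+\delta}\le C.
\end{equation}

\section{Caccioppoli type inequality and comparison on time slices}\label{sec:cacc}

For a map $u$ of the space variable we set
\[
E_u(x,r):=\Big(\fint_{B_r(x)}|V(Du)-(V(Du))_{B_r(x)}|^2\dd y\Big)^{\frac12},\qquad
M_u(x,r):=\Big(\fint_{B_r(x)}|V(Du)|^2\dd y\Big)^{\frac12}.
\]
We omit the center when it is clear. By the triangle inequality,
\begin{equation}\label{Mdiff}
|M_u(\theta r)-M_u(r)|\le2\theta^{-n/2}E_u(r)\qquad\text{for }0<\theta<1.
\end{equation}

The next lemma is classical for $p$-growth, and its analogue for the Stokes system with $\varphi''$ almost monotone is due to Diening and Kaplick\'y \cite{DK}. We give a proof for general $\varphi$.

\begin{lemma}\label{lem:hom}
There is $s\in(2,\frac52]$ such that every weak solution $h\in W^{1,\varphi}(B_r)$ of $\div A(Dh)=0$ satisfies
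\[
\Big(\fint_{B_{r/2}}|\nabla V(Dh)|^s\dd x\Big)^{1/s}\le\frac crE_h(r).
\]
\end{lemma}

\begin{proof}
Diening and Ettwein \cite{DE} proved that $V(Dh)\in W^{1,2}_{\loc}(B_r)$ under Assumption~\ref{A1}. Fix a matrix $Q\ne0$ and a smooth function $\psi$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Split
\[
A=A_1+A_2,\qquad A_1(P):=\psi(|P|/|Q|)A(P).
\]

\textit{Step 1. (Pointwise inequalities)}
For $P,P'\in\X$, let $d:=|V(P')-V(P)|$ and $d_Q:=|V(P)-V(Q)|$. We claim that
\begin{align}
|A_1(P)||P'-P|&\le c(d_Qd+d^2),\label{pt1}\\
|A_1(P)||P'-Q|&\le c(d_Q^2+d^2),\label{pt2}\\
|A_2(P')-A_2(P)||P-Q|&\le c(d_Qd+d^2).\label{pt3}
\end{align}
By \eqref{Vequiv}, $|A(P)||P'-P|$ is at most $c|V(P)|d$ if $|P'-P|\le|P|$, and at most $cd^2$ otherwise. If $A_1(P)\ne0$, then $|P|\le|Q|/2$, and so $|V(P)|\le|V(Q)|\le cd_Q$. This gives \eqref{pt1}. It also gives \eqref{pt2}, because $|A_1(P)||P-Q|\le c\varphi(|Q|)\le cd_Q^2$.

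If $|P'-P|\ge\frac1{16}(|P|+|Q|)$, the left hand side of \eqref{pt3} is at most $c\varphi(|P'-P|)\le cd^2$. Otherwise, either $|P|,|P'|\le|Q|/4$ and it vanishes, or $|P|\sim|P'|\sim|P|+|Q|$. In the last case it is at most $c\,a(|P|+|Q|)|P'-P||P-Q|\le c\,d\,d_Q$.

\textit{Step 2. (Caccioppoli inequality)}
Let $B_{2\rho}\Subset B_r$ be any ball. Take $\eta\in C^\infty_c(B_{2\rho})$ with $0\le\eta\le1$, $\eta=1$ on $B_\rho$ and $\rho|\nabla\eta|+\rho^2|\nabla^2\eta|\le c$. Fix a unit vector $e$ and a small $\tau>0$. Write $\xi=Dh$, $V=V(\xi)$, $\xi_\lambda(x)=\xi(x+\lambda e)$ and $\delta_\tau w(x)=w(x+\tau e)-w(x)$. Set
\[
z:=\delta_\tau h-\tau Qe=\int_0^\tau(\xi_\lambda-Q)e\dd\lambda,\qquad\omega:=\nabla(\eta^2).
\]
Testing the system with $\delta_{-\tau}(\eta^2z)$ and using \eqref{mono}, we find
\[
c_0\int\eta^2|\delta_\tau V|^2\dd x\le-\int\delta_\tau A_2(\xi):z\otimes\omega\dd x-\int A_1(\xi):\delta_{-\tau}(z\otimes\omega)\dd x .
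\]
The first integrand on the right is bounded by
\[
|\omega|\int_0^\tau\big(|A_2(\xi_\tau)-A_2(\xi_\lambda)|+|A_2(\xi)-A_2(\xi_\lambda)|\big)|\xi_\lambda-Q|\dd\lambda,
\]
to which we apply \eqref{pt3} with $P=\xi_\lambda$. The second is bounded by
\[
|A_1(\xi)||\omega|\int_{-\tau}^\tau|\xi_\lambda-\xi|\dd\lambda+|A_1(\xi)||\delta_{-\tau}\omega|\int_{-\tau}^0|\xi_\lambda-Q|\dd\lambda,
\]
to which we apply \eqref{pt1} and \eqref{pt2} with $P=\xi$. Each time, $d$ is an increment of $V$ over a distance at most $\tau$. Since $V\in W^{1,2}_{\loc}$, the terms containing $d^2$ contribute $O(\tau^3)$ after integration. Dividing by $\tau^2$ and letting $\tau\to0$, we arrive at
\[
\int\eta^2|\partial_eV|^2\dd x\le c\int\eta|\nabla\eta||V-V(Q)||\partial_eV|\dd x+\frac c{\rho^2}\int_{B_{2\rho}}|V-V(Q)|^2\dd x .
\]
By continuity this also holds for $Q=0$. Choose $Q$ with $V(Q)=(V)_{B_{2\rho}}$. Young's inequality gives
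\begin{equation}\label{cacc}
\fint_{B_\rho}|\nabla V|^2\dd x\le\frac c{\rho^2}\fint_{B_{2\rho}}|V-(V)_{B_{2\rho}}|^2\dd x .
\end{equation}
By the Sobolev--Poincar\'e inequality, this is a reverse H\"older inequality for $\nabla V$. Gehring's lemma, followed by \eqref{cacc} and a covering argument, completes the proof.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $u\in W^{1,\varphi}(B_r)$ solve $\div A(Du)=F$ with $F\in L^2(B_r)$. Let $h\in u+W_0^{1,\varphi}(B_r)$ be the solution of $\div A(Dh)=0$. Set
\[
\cF:=r\Big(\fint_{B_r}|F|^2\dd x\Big)^{1/2},\qquad X:=\Big(\fint_{B_r}|V(Du)-V(Dh)|^2\dd x\Big)^{1/2}.
\]
Then, with $p'=p/(p-1)$,
\begin{equation}\label{comp}
X^2\le c\,\cF\big(1+M_u(r)^2\big)^{1/p}+c\,\cF^{p'}.
\end{equation}
In particular, if $\cF\le1$, then
\begin{equation}\label{comp2}
X\le c\,\cF^{1/2}(1+M_u(r)).
\end{equation}
\end{lemma}

\begin{proof}
Test both systems with $u-h$. By \eqref{mono}, Sobolev's inequality and \eqref{Vfacts},
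\[
X^2\le c\fint_{B_r}|F||u-h|\dd x\le c\,\cF\Big(\fint_{B_r}|Du-Dh|^p\dd x\Big)^{1/p}\le c\,\cF\big(1+M_u(r)^2+X^2\big)^{1/p}.
\]
Young's inequality gives \eqref{comp}.
\end{proof}

We shall use without comment that, on a ball of radius $\theta r$ contained in $B_r$, both $|E_u-E_h|$ and $|M_u-M_h|$ are at most $\theta^{-n/2}X$.

\section{Iteration and proofs of Theorems~\ref{thm:plane} and \ref{thm:slice}}\label{sec:iter}

In this section we fix $t$ in a compact interval $J\subset(0,T)$ and write $E,M$ for $E_{u(t)},M_{u(t)}$. We apply Lemma~\ref{lem:comp} to \eqref{slice}. By H\"older's inequality,
\begin{equation}\label{Fr}
\cF\le Cr^{1-\frac n{2+\delta}},
\end{equation}
uniformly in $t\in J$ and in the center of the ball.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
(i) Let $n=2$, so that \eqref{Fr} reads $\cF\le Cr^{2\kappa}$ with $\kappa>0$. Lemma~\ref{lem:hom} and Poincar\'e's inequality give $E_h(\theta r)\le c\theta^{1-2/s}E_h(r)$ for $\theta\le\frac12$. Fix $\theta$ with $c\theta^{1-2/s}\le\frac12$. Let $r_0$ be small, and denote by $E_j,M_j$ the values of $E,M$ at the radius $\theta^jr_0$. By \eqref{comp2} and \eqref{Mdiff},
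\[
E_{j+1}\le\tfrac12E_j+C\theta^{j\kappa}(1+M_j),\qquad M_{j+1}\le M_j+2\theta^{-1}E_j .
\]
The quantity $S_j:=1+M_j+4\theta^{-1}E_j$ therefore satisfies $S_{j+1}\le(1+C\theta^{j\kappa})S_j$, and so it is bounded. The first inequality then shows that $E_j$ decays geometrically. By Campanato's criterion, $V(Du(t))$ is locally H\"older continuous in $x$, uniformly for $t\in J$. Interpolating with \eqref{Vtime}, we see that it is locally H\"older continuous in $(x,t)$. The same holds for $Du$, since $V^{-1}$ is locally H\"older continuous.

(ii) Now $s<n$. Lemma~\ref{lem:hom} and the embedding $W^{1,s}\subset L^{ns/(n-s)}$ give $M_h(\theta r)\le c\theta^{1-n/s}M_h(r)$. Set
\[
\kappa_1:=\frac{2n}s-2,\qquad\kappa_2:=p'\Big(\frac n{2+\delta}-1\Big).
\]
Then $\kappa_1<n-2\le p$, and $\kappa_2<p$ because $n\le2p$. Fix $\kappa$ with $\max\{\kappa_1,\kappa_2\}<\kappa<p$. By \eqref{comp}, \eqref{Fr} and Young's inequality, for $r\le1$ and any $\varepsilon>0$,
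\[
M(\theta r)^2\le c\big(\theta^{-\kappa_1}+\theta^{-n}\varepsilon\big)M(r)^2+C_{\theta,\varepsilon}\,r^{-\kappa}.
\]
Choose $\theta$ and then $\varepsilon$ so that the coefficient of $M(r)^2$ is at most $\frac12\theta^{-\kappa}$. Iteration gives $M(r)^2\le Cr^{-\kappa}$, and hence $\fint_{B_r}|Du(t)|^p\dd x\le Cr^{-\kappa}$. By Morrey's lemma, $u(t)$ is locally bounded in $C^{0,1-\kappa/p}$, uniformly for $t\in J$. Since $u$ is Lipschitz in time with values in $L^2$, the claim follows by interpolation.
\end{proof}

For Theorem~\ref{thm:slice} we need two results from \cite{OSS}, valid under Assumptions~\ref{A1} and \ref{A2}. We state them in terms of $V$, using the equivalence of the excess functionals recalled in \cite[Section 2]{OSS}.

\begin{enumerate}
\item[(a)] There are $\varepsilon_0,\beta\in(0,1)$ such that, if $\div A(Dh)=0$ in $B_r$ and $E_h(r)\le\varepsilon_0M_h(r)$, then $E_h(\theta r)\le c\theta^\beta E_h(r)$ for all $\theta\in(0,1)$. This is Lemma 5.2 of \cite{OSS}, iterated as in Lemma 5.3 there, for time-independent solutions.
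\item[(b)] For every $M_0$ there is $\varepsilon(M_0)>0$ such that $z\notin\Sigma$ whenever, for some $Q_r(z)\Subset\Omega_T$,
\[
\fint_{Q_r(z)}|V(Du)|^2\le M_0^2,\qquad\fint_{Q_r(z)}|V(Du)-(V(Du))_{Q_r(z)}|^2\le\varepsilon(M_0)^2.
\]
This is Lemma 7.1 of \cite{OSS} together with the proof of Theorem 1.1 there.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:slice}]
Fix $t\in(0,T)$.

\textit{Step 1. (Exceptional points)}
For small $r$ set
\[
W_r(x):=\sup_{|t'-t|<r^2}|V(Du(x,t'))-V(Du(x,t))|.
\]
By \eqref{morrey}, $\|W_r\|^2\le Cr^{2+4\gamma}$. Let $\kappa>0$. We call $x\in\Omega$ \emph{good} if, for all sufficiently small $r$,
\begin{equation}\label{good}
r^2\fint_{B_r(x)}|\partial_tu(t)|^2\dd y+\fint_{B_r(x)}W_r^2\dd y\le r^{2\kappa}.
\end{equation}
Fix $\kappa$ so small that
\[
2+\delta_1:=\min\{(1-\kappa)(2+\delta),\,2+4\gamma-2\kappa,\,\tfrac52\}>2.
\]
Let $\rho=2^{-j}$. By \eqref{slice}, the bound on $W_\rho$ and Vitali's lemma, the points of a compact subset of $\Omega$ at which \eqref{good} fails for some $r\in(\rho/2,\rho]$ can be covered by $C\rho^{-(n-2-\delta_1)}$ balls of radius $5\rho$. Hence the set of points that are not good has Hausdorff dimension at most $n-2-\delta_1$.

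At a good point, \eqref{comp2} gives, for small $r$,
\begin{equation}\label{goodcomp}
X\le cr^{\kappa/2}(1+M(r)).
\end{equation}
Moreover, the square roots of the two averages in (b) are at most $M(r)+r^\kappa$ and $E(r)+r^\kappa$, respectively.

\textit{Step 2. (Lower bound for the excess)}
We claim that there is $c_2>0$ such that, if $x$ is good and $(x,t)\in\Sigma$, then
\begin{equation}\label{lower}
E(x,r)\ge c_2(1+M(x,r))\qquad\text{for all sufficiently small }r.
\end{equation}
Suppose that this fails at a very small radius $r$. If $M(r)\le1$, then $E(r)\le2c_2$, and (b) gives $(x,t)\notin\Sigma$, provided that $3c_2\le\varepsilon(2)$.

Suppose then that $M(r)>1$, so that $E(r)\le2c_2M(r)$. Fix $\theta$ such that $c\theta^\beta\le\frac12$ in (a), and let $E_j,M_j$ be the values of $E,M$ at the radius $\theta^jr$. Assume that
\begin{equation}\label{ind}
\tfrac12M_0\le M_i\le2M_0\quad\text{and}\quad E_i\le\tfrac18\varepsilon_0M_0\qquad\text{for }0\le i\le j.
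\end{equation}
This holds for $j=0$ if $c_2$ is small. By \eqref{goodcomp}, the comparison map in each ball $B_{\theta^ir}$, $i\le j$, satisfies the hypothesis of (a). Therefore
\[
E_{i+1}\le\tfrac12E_i+c(\theta^ir)^{\kappa/2}M_0,\qquad\text{and so}\qquad\sum_{i=0}^{j+1}E_i\le(4c_2+cr^{\kappa/2})M_0 .
\]
If $c_2$ and $r$ are small, this and \eqref{Mdiff} give \eqref{ind} for $j+1$. Hence $M_j$ is bounded and $E_j\to0$. Again (b) gives $(x,t)\notin\Sigma$. This contradiction proves \eqref{lower}.

\textit{Step 3. (Counting)}
Let $S_k$ be the set of good points $x$ with $(x,t)\in\Sigma$ and $\operatorname{dist}(x,\partial\Omega)>1/k$ such that \eqref{good} and \eqref{lower} hold for all $r\le1/k$. It suffices to show that $\dim_{\mathcal H}S_k\le n-s$ for each $k$.

Fix $\theta\in(0,\frac14)$. Let $x\in S_k$, and let $h$ be the comparison map in $B_r(x)$. Let $\{y_i\}\subset B_{r/4}(x)$ be points at mutual distance at least $\theta r/4$. The balls $B_{\theta r}(y_i)$ have bounded overlap and lie in $B_{r/2}(x)$. By Poincar\'e's inequality and Lemma~\ref{lem:hom},
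\[
\sum_iE_h(y_i,\theta r)^s\le c(\theta r)^{s-n}\int_{B_{r/2}(x)}|\nabla V(Dh)|^s\dd y\le c\,\theta^{s-n}E_h(x,r)^s.
\]
By \eqref{goodcomp} and \eqref{lower}, $X\le cr^{\kappa/2}E(x,r)$. Hence there is $r_0=r_0(\theta,k)$ such that, for $r\le r_0$,
\begin{equation}\label{count}
\sum_iE(y_i,\theta r)^s\le c_3\theta^{s-n}E(x,r)^s,
\end{equation}
where $c_3$ does not depend on $\theta$.

Let $r_j=\theta^jr_0$, and let $Y_j$ be a maximal subset of $S_k$ whose points are at mutual distance at least $r_j/4$. Every point of $Y_{j+1}$ lies in $B_{r_j/4}(x)$ for some $x\in Y_j$. So \eqref{lower} and \eqref{count} give
\[
c_2^s\,\#Y_j\le\sum_{y\in Y_j}E(y,r_j)^s\le C(c_3\theta^{s-n})^j .
\]
Thus $\dim_{\mathcal H}S_k\le n-s+\log c_3/\log(1/\theta)$. We let $\theta\to0$, and the theorem follows with $\delta_0=\min\{\delta_1,s-2\}$.
\end{proof}

\section{Power-law fluids and proof of Theorem~\ref{thm:fluid}}\label{sec:fluid}

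We first estimate the convective term by the degenerate dissipation.

\begin{lemma}\label{lem:conv}
Let $\xi,\tilde\xi\in L^2(\T^2,\X)$ satisfy $\|\xi\|+\|\tilde\xi\|\le K$ and $V(\xi)\in W^{1,2}$. Then, for all $w\in W^{1,2}(\T^2,\R^2)$ and $\lambda\ge1$,
\[
\int|\xi||w|^2\dd x\le C\lambda\|w\|^2+C\lambda^{1-p}\Big(\int_{\{|\xi|>\lambda\}}a(|\xi|+|\tilde\xi|)|\cE w|^2\dd x+\|\nabla V(\xi)\|^2\|w\|^2\Big),
\]
where $C=C(K,p,q)$.
\end{lemma}

\begin{proof}
Let $\chi:=(|\xi|^{1/2}-\lambda^{1/2})_+$, so that $|\xi|\le2\chi^2+2\lambda$. On $\{|\xi|>\lambda\}$ we have $\varphi'(|\xi|+|\tilde\xi|)\ge\varphi'(|\xi|)\ge\lambda^{p-1}/c$. The function $\chi$ is a Lipschitz function of $|V(\xi)|$, and on this set
\[
|\nabla\chi|^2\le\frac{c|\nabla V(\xi)|^2}{\varphi'(|\xi|)}\le c\lambda^{1-p}|\nabla V(\xi)|^2,\qquad
\frac{\chi^2}{a(|\xi|+|\tilde\xi|)}\le c\lambda^{1-p}(|\xi|+|\tilde\xi|)^2 .
\]
Strauss' inequality \cite{Str} states, in two dimensions, that $\|z\|\le c(\|\cE z\|_1+\|z\|_1)$ for vector fields $z\in W^{1,1}$. For $z=\chi w$ it gives
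\[
\|\chi w\|\le c\big(\|\chi\,\cE w\|_1+\|\nabla\chi\|\|w\|+\|\chi\|\|w\|\big).
\]
We have $\|\chi\|^2\le\|\xi\|_1\le C$. The claim follows by squaring and applying the Cauchy--Schwarz inequality, with weight $a(|\xi|+|\tilde\xi|)$, to the first term.
\end{proof}

On time slices we use the interior Campanato estimate of Diening, Kaplick\'y and Schwarzacher, in the following form. This is the only place where $\varphi''$ is required to be almost monotone.

\begin{theorem}[\cite{DKS}]\label{thm:DKS}
Let $A$ and $\varphi$ be as in Theorem~\ref{thm:fluid}. There is $\beta_0>0$ such that the following holds for $0<\beta<\beta_0$. Let $G\in C^\beta(B_4,\X)$, and let $u\in W^{1,\varphi}(B_4,\R^2)$ be divergence free and satisfy
\[
\int_{B_4}(A(\cE u)-G):\cE\phi\dd x=0\qquad\text{for all divergence-free }\phi\in C_c^\infty(B_4,\R^2).
\]
Then $A(\cE u)\in C^\beta(B_1)$, with a bound in terms of $\|G\|_{C^\beta(B_4)}$ and $\int_{B_4}\varphi(|\cE u|)\dd x$.
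\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:fluid}]
Let $H_k$ be the space of divergence-free trigonometric polynomials of degree at most $k$. Consider the Galerkin system \eqref{gal} with
\[
H=H_k,\qquad\cB=\cE,\qquad\xi_0=0,\qquad f=b-u\cdot\nabla u,
\]
whose initial value is the projection of $u_0$. In Steps 1--3 we omit the index $k$.

\textit{Step 1. (Spatial derivatives)}
As in \cite{MNRR}, we test with $u$ and with $-\Delta u$. In both cases the convective term vanishes; for $-\Delta u$ this is the classical identity for periodic planar fields. Approximating $-\Delta u$ by second difference quotients and using \eqref{mono}, we get $\langle A(\xi),\cE(-\Delta u)\rangle\ge c_0\|\nabla V\|^2$. Hence the solution exists on $[0,T]$, and
\begin{equation}\label{H1}
\sup_t\|u\|_{W^{1,2}}^2+\int_0^T\|V\|_{W^{1,2}}^2\dd t\le C.
\end{equation}
By Korn's and Sobolev's inequalities and \eqref{Vfacts},
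\[
\|u\cdot\nabla u\|^2\le\|u\|_8^2\|Du\|_{8/3}^2\le C\|Du\|_4\le C(1+\|V\|_8^2)\le C(1+\|V\|_{W^{1,2}}^2).
\]
Thus $\int_0^T\|f\|^2\dd t\le C$.

\textit{Step 2. (First bound on the time derivative)}
Since $\div u=0$, we have
\[
\langle f',v\rangle=\langle\partial_tb,v\rangle-\int\cE u:v\otimes v\dd x.
\]
Lemma~\ref{lem:conv}, with $\tilde\xi=0$ and $w=v$, gives for all $\lambda\ge1$
\begin{equation}\label{fv}
|\langle f',v\rangle|\le C\lambda(1+\|v\|^2)+C\lambda^{1-p}\big(\cD+\|\nabla V\|^2\|v\|^2\big).
\end{equation}
Since $p>1$, we can fix $\lambda$ so large that Lemma~\ref{lem:first} applies, with $k(t)=C(1+\|\nabla V(t)\|^2)$. Therefore, on every compact interval $J\subset(0,T)$,
\begin{equation}\label{firstfluid}
\sup_J\|v\|+\|V\|_{W^{1,2}(\T^2\times J)}\le C.
\end{equation}

\textit{Step 3. (H\"older continuity of the time derivative)}
We verify \eqref{fhyp}. Let $I\subset J$ with $|I|\le1$; longer intervals can be subdivided. Integrate \eqref{fv} over $I$, with $\lambda=|I|^{-1/p}$. By \eqref{firstfluid},
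\[
\int_I|\langle f',v\rangle|\dd t\le C|I|^{1-1/p}.
\]
By \eqref{firstfluid} and the trace theorem in three variables, $\sup_J\|V\|_4\le C$. Hence $\sup_J\|\cE u\|_{2p}\le C$. Moreover $\|V(t)-V(t')\|\le C|t-t'|^{1/2}$, so \eqref{Vfacts} and Jensen's inequality give
\[
\|\cE u(t)-\cE u(t')\|_1\le C|t-t'|^{1/(2q)}\qquad\text{for }t,t'\in J.
\]
Let $r:=p+1\in(2,2p)$. Interpolation, Korn's inequality and the bound on $v$ show that $u$ is bounded in $C^\sigma(J;W^{1,r})$ for some $\sigma=\sigma(p,q)\in(0,1-\frac1p)$. Since $W^{1,r}\subset L^\infty$, it follows that
\begin{equation}\label{freg}
\|u\|_{C^\sigma(J;W^{1,r})}+\|f\|_{C^\sigma(J;L^r)}\le C.
\end{equation}
So \eqref{fhyp} holds. By Proposition~\ref{prop:main}, $v$ is bounded in $C^\gamma(J';L^2)$ for every $J'\Subset(0,T)$.

\textit{Step 4. (Passage to the limit)}
The fields $A(\cE u_k)$ are bounded in $L^{q/(q-1)}(\T^2\times(0,T))$. Thus each Fourier coefficient of $u_k$ is equicontinuous in time, and by \eqref{H1} a subsequence converges in $C([0,T];L^2)$ to some $u$. By \eqref{firstfluid} and Rellich's theorem, we may assume that $V(\cE u_k)$, and hence $\cE u_k$, converges almost everywhere. Therefore $A(\cE u_k)\rightharpoonup A(\cE u)$, and $u$ is a weak solution. It satisfies \eqref{H1}, \eqref{firstfluid} and \eqref{freg}, and $u\in C^{1,\gamma}_{\loc}((0,T);L^2)$.

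\textit{Step 5. (Regularity of the gradient)}
Let $J\subset(0,T)$ be a compact interval. By Lemma~\ref{lem:interp} and \eqref{freg}, the field $F:=\partial_tu-f$ is bounded in $L^{2+\delta}(\T^2)$ for $t\in J$, for some $\delta>0$. By continuity in time, for every $t\in J$ and every smooth divergence-free $\phi$,
\[
\langle F(t),\phi\rangle+\langle A(\cE u(t)),\cE\phi\rangle=0.
\]
Constant test functions show that $F(t)$ has zero mean. Solve $\Delta z=F(t)$ and set $G:=2\cE z-(\div z)\,\mathrm{Id}$. Then $G$ is symmetric, $\div G=F(t)$, and $G$ is bounded in $W^{1,2+\delta}\subset C^\beta$ for small $\beta>0$. By Theorem~\ref{thm:DKS}, $A(\cE u(t))$ is bounded in $C^\beta(\T^2)$.

By Assumption~\ref{A1}, $\cE u(t)$ is then bounded, and $|P-Q|^{q-1}\le C|A(P)-A(Q)|$ on bounded sets. So $\cE u(t)$ is bounded in $C^{\beta/(q-1)}$. The same is true of $Du(t)$, by the Schauder estimate for $\Delta u=2\div\cE u$. Since $u$ is Lipschitz in time with values in $L^2$, interpolation shows that $Du$ is H\"older continuous on $\T^2\times J$.

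\textit{Step 6. (Uniqueness)}
Let $\tilde u\in L^\infty(0,T;W^{1,2})$ be another weak solution with the same data, and let $w:=u-\tilde u$. The convective terms belong to $L^\infty_tL^{3/2}_x$, and $w\in L^\infty_tL^3_x$. So, after mollification, $w$ is an admissible test function, and
\[
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|w\|^2+\nu\int a(|\cE u|+|\cE\tilde u|)|\cE w|^2\dd x\le\int|\cE u||w|^2\dd x .
\]
Apply Lemma~\ref{lem:conv} with $\xi=\cE u$, $\tilde\xi=\cE\tilde u$ and $\lambda$ large. We obtain
\[
\tfrac{\mathrm d}{\mathrm dt}\|w\|^2\le C\big(1+\|\nabla V(\cE u)\|^2\big)\|w\|^2 .
\]
By \eqref{H1} and Gronwall's lemma, $w=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABES} P. Auscher, S. Bortz, M. Egert and O. Saari, \emph{On regularity of weak solutions to linear parabolic systems with measurable coefficients}, J. Math. Pures Appl. 121 (2019), 216--243.

\bibitem{Bau} F. B\"auerlein, \emph{Partial gradient regularity for parabolic systems with degenerate diffusion and H\"older continuous coefficients}, arXiv:2407.17837.

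\bibitem{BDM} V. B\"ogelein, F. Duzaar and G. Mingione, \emph{The regularity of general parabolic systems with degenerate diffusion}, Mem. Amer. Math. Soc. 221 (2013).

\bibitem{BK} J. Burczak and P. Kaplick\'y, \emph{Evolutionary, symmetric $p$-Laplacian. Interior regularity of time derivatives and its consequences}, Commun. Pure Appl. Anal. 15 (2016), 2401--2445.

\bibitem{DF} E. DiBenedetto and A. Friedman, \emph{H\"older estimates for nonlinear degenerate parabolic systems}, J. Reine Angew. Math. 357 (1985), 1--22.

\bibitem{DE} L. Diening and F. Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. 20 (2008), 523--556.

\bibitem{DK} L. Diening and P. Kaplick\'y, \emph{$L^q$ theory for a generalized Stokes system}, Manuscripta Math. 141 (2013), 333--361.

\bibitem{DKS} L. Diening, P. Kaplick\'y and S. Schwarzacher, \emph{Campanato estimates for the generalized Stokes system}, Ann. Mat. Pura Appl. 193 (2014), 1779--1794.

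\bibitem{DMS} F. Duzaar, G. Mingione and K. Steffen, \emph{Parabolic systems with polynomial growth and regularity}, Mem. Amer. Math. Soc. 214 (2011).

\bibitem{FSc} J. Frehse and S. Schwarzacher, \emph{On regularity of the time derivative for degenerate parabolic systems}, SIAM J. Math. Anal. 47 (2015), 3917--3943.

\bibitem{FSe} J. Frehse and G. A. Seregin, \emph{Full regularity for a class of degenerated parabolic systems in two spatial variables}, Manuscripta Math. 99 (1999), 517--539.

\bibitem{GKY} B. Guo, S. Kim and B. Yan, \emph{Irregular diffusions and loss of regularity in polyconvex gradient flows}, arXiv:2601.01035.

\bibitem{Kap} P. Kaplick\'y, \emph{Regularity of flows of a non-Newtonian fluid subject to Dirichlet boundary conditions}, Z. Anal. Anwendungen 24 (2005), 467--486.

\bibitem{KMS} P. Kaplick\'y, J. M\'alek and J. Star\'a, \emph{Global-in-time H\"older continuity of the velocity gradients for fluids with shear-dependent viscosities}, NoDEA 9 (2002), 175--195.

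\bibitem{Lions} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, Paris, 1969.

\bibitem{MNRR} J. M\'alek, J. Ne\v cas, M. Rokyta and M. R\r u\v zi\v cka, \emph{Weak and measure-valued solutions to evolutionary PDEs}, Chapman \& Hall, London, 1996.

\bibitem{Min} G. Mingione, \emph{Regularity of minima: an invitation to the dark side of the calculus of variations}, Appl. Math. 51 (2006), 355--426.

\bibitem{MRS} S. M\"uller, M. O. Rieger and V. \v Sver\'ak, \emph{Parabolic systems with nowhere smooth solutions}, Arch. Ration. Mech. Anal. 177 (2005), 1--20.

\bibitem{NS} J. Ne\v cas and V. \v Sver\'ak, \emph{On regularity of solutions of nonlinear parabolic systems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 18 (1991), 1--11.

\bibitem{OSS} J. Ok, G. Scilla and B. Stroffolini, \emph{Partial regularity for degenerate parabolic systems with general growth via caloric approximations}, arXiv:2307.14779.

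\bibitem{OSSU} J. Ok, G. Scilla and B. Stroffolini, \emph{Regularity theory for parabolic systems with Uhlenbeck structure}, arXiv:2302.05649.

\bibitem{Str} M. J. Strauss, \emph{Variations of Korn's and Sobolev's inequalities}, Proc. Sympos. Pure Math. 23, Amer. Math. Soc., 1973, 207--214.

\bibitem{SY} V. \v Sver\'ak and X. Yan, \emph{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA 99 (2002), 15269--15276.

\bibitem{Wid} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971), 299--308.

\end{thebibliography}

\end{document}
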